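\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ic}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal contours in several variables]{The optimal contour problem for holomorphic integrals in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a holomorphic $n$-form on a complex manifold $X$ of dimension $n\ge2$. We prove that the infimum of $\int|\Omega|$ over the contours homologous to a given contour $\Gamma$ equals the maximum of $|\int_\Gamma h\Omega|$ over the holomorphic functions $h$ on $X$ with $|h|\le1$. The contours have integer coefficients, and for $n\ge3$ one can use deformations of $\Gamma$ if $\Gamma$ carries the fundamental group. This gives the best average phase that contour deformation can reach in a prescribed domain. For periodic variables there is a critical width of the deformation, equal to the least width of a positive representation of the weight. In two-dimensional $U(1)$ gauge theory with complex coupling, the sign problem is exponential below this width, with a rate that we identify, and can be made arbitrarily mild above it. The latter disproves a no-go statement in the literature. The main formula holds for every continuous weight, and so also gives the least $J$-volume in a homology class. The proofs rest on a scissors congruence for parallelepipeds in $\C^n$ and on duality for the $\bar\partial$-operator.
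\end{abstract}

\keywords{sign problem, contour deformation, average phase, $J$-volume, calibration, positive representation}

\maketitle

\section{Introduction}

This paper concerns the optimization problem behind the contour deformation method, as formulated by Lawrence and Yamauchi \cite{LY1,LY2}. The partition function of a lattice model with $n$ degrees of freedom is an integral
\[
Z=\int_\Gamma\Omega,\qquad \Omega=f(z)\,\dd z_1\wedge\dots\wedge\dd z_n,
\]
where $\Gamma$ is the real configuration space and $f$ is holomorphic on a complex neighborhood $X$ of $\Gamma$. When $f$ is not positive on $\Gamma$, Monte Carlo methods sample $|\Omega|$, and their cost is governed by the \emph{average phase} $|Z|/\int_\Gamma|\Omega|$. This ratio is usually exponentially small in $n$, which is known as the sign problem. Moving the contour inside $X$ preserves $Z$ and changes the denominator, see the reviews \cite{ABBW,AS}. One therefore wants to find
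\begin{equation}\label{problem}
\inf\Big\{\int_\gamma|\Omega|:\ \gamma\text{ homologous to }\Gamma\text{ in }X\Big\}.
\end{equation}

As observed in \cite{LY2}, every closed form dominated by $|\Omega|$ gives a lower bound for \eqref{problem}. This is the principle of calibrations of Harvey and Lawson \cite{HL}. The paper \cite{LY2} also gives a Lagrange duality argument that identifies the best such bound with a relaxation of \eqref{problem} in which contours have real coefficients; duality of this kind goes back to Federer \cite{Fed}. The relaxed problem is convex, whereas \eqref{problem} is not. Finally, it is stated in \cite{LY2}, and repeated in \cite{AS}, that for many complex couplings the exponential sign problem of two-dimensional $U(1)$ gauge theory cannot be removed by any contour deformation.

A second approach to the sign problem replaces $\Omega/Z$ by a \emph{positive representation}, that is, by a probability measure on $X$ which gives the same averages to holomorphic observables. As proven by Weingarten \cite{Wei}, Salcedo \cite{Sal1}, and Seiler and Wosiek \cite{SW}, such measures exist in great generality. Lower bounds for the width of their support were obtained in \cite{Sal2}. These measures are not constructed from contours.

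Problem \eqref{problem} also occurs in geometry. If $|\Omega|$ is replaced by the density coming from a Hermitian metric, the integral becomes the $J$-volume of Borrelli \cite{Bor}, studied by Lotay and Pacini \cite{LP}. Pacini \cite{Pac} used the infimum \eqref{problem}, for forms $\Omega$ that need not be holomorphic, to extend the notion of extremal length to higher dimensions.

Our goal is to evaluate \eqref{problem} on every complex manifold of dimension $n\ge2$ and for every continuous density. The paper is organized as follows:
\begin{itemize}
\item In Section~\ref{s:def} we define weights and the least cost of a chain.
\item In Section~\ref{s:main} we state the formula for the least cost and its consequences for the sign problem.
\item Sections~\ref{s:flat}--\ref{s:tubes} contain the proofs. We first treat model cells in $\C^n$, then show that nearby cells cancel, deduce the formula, pass from homology to homotopy, and finally study tubes.
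\end{itemize}

\section{Weights and Least Cost}\label{s:def}

Let $X$ be a connected complex manifold of dimension $n\ge2$. In a chart we write $\dd z=\dd z_1\wedge\dots\wedge\dd z_n$ and denote Lebesgue measure by $\dd V$.

\begin{definition}
A \emph{weight} $w$ assigns to each holomorphic chart $z$ a continuous function $w_z\ge0$, so that $w_z=w_{z'}|\det(\partial z'/\partial z)|$. A continuous $(n,0)$-form $\eta=g\,\dd z$ defines the weight $|\eta|$ with $|\eta|_z=|g|$. If $\alpha$ is a $(0,n)$-form and $\dd z\wedge\alpha=\alpha_z\dd V$, we write $w|\alpha|$ for the measure $w_z|\alpha_z|\dd V$, which does not depend on the chart.
\end{definition}

The $J$-volume of a Hermitian metric $(g_{j\bar k})$ corresponds to $w_z=\det(g_{j\bar k})^{1/2}$. By a \emph{chain} we always mean a finite combination of smooth singular simplices with \emph{integer} coefficients.

\begin{definition}
The \emph{cost} of a Lipschitz map $\sigma$ from an $n$-dimensional polytope or manifold to $X$ is $W(\sigma)=\int w_z(\sigma)\,|\sigma^*\dd z|$. For an $n$-chain $c=\sum a_j\sigma_j$ with distinct $\sigma_j$ we set $W(c)=\sum|a_j|W(\sigma_j)$. The \emph{least cost} of $c$ is
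\[
\|c\|=\|c\|_w=\inf\big\{W(c+\partial b):\ b\text{ is an $(n+1)$-chain in }X\big\}.
\]
When $X$ is an open set $U\subset\C^n$ and $w=|\dd z|$, we speak of the \emph{flat cost} and write $[c]_U$ for the least cost.
\end{definition}

The chain $c$ need not be closed. Clearly $\|-c\|=\|c\|$ and $\|c+c'\|\le\|c\|+\|c'\|$.

We call $\sigma$ \emph{null} if $\sigma^*\dd z=0$. This is so when the image of $\sigma$ lies in a complex hypersurface, in particular when some coordinate $z_j$ is constant on it. It is also so when $\sigma$ has real rank less than $n$. We write $c\equiv c'$ if $c-c'$ is a boundary plus a combination of null simplices. In this case $\|c\|=\|c'\|$. Since holomorphic $n$-forms $\eta$ are closed, we also have $\int_c\eta=\int_{c'}\eta$.

\begin{convention}\label{cells}
A \emph{cell} is a smooth map of a compact oriented convex $n$-polytope. We regard it as a chain by triangulating the polytope affinely. Up to $\equiv$, this chain does not depend on the triangulation and is additive under subdivision. Indeed, two affine chains with the same multiplicity almost everywhere differ by a boundary and by simplices of rank less than $n$. It follows that \emph{the sum of the oriented facets of a smooth map of a convex $(n+1)$-polytope is $\equiv0$}.
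\end{convention}

\begin{convention}
We denote the open unit polydisc by $\Delta$. A \emph{standard chart} is one whose image contains $3\overline\Delta$. For chains in the part $3\Delta$ of a standard chart we have $\|c\|\le C[c]_{3\Delta}$, where $C$ is the maximum of $w_z$ on $3\overline\Delta$. We also fix a strictly positive weight $w_0$ on $X$ and denote its cost by $W_0$.
\end{convention}

\section{Main Results}\label{s:main}

\begin{theorem}\label{thm:dual}
Let $X$ be a connected complex manifold of dimension $n\ge2$, $w$ a weight, and $c$ an $n$-chain in $X$. Then
\begin{equation}\label{dual}
\|c\|_w=\max\Big\{\Big|\int_c\eta\Big|:\ \eta\text{ is a holomorphic $n$-form on }X,\ |\eta|\le w\Big\}.
\end{equation}
\end{theorem}

We prove Theorem~\ref{thm:dual} in Section~\ref{s:dual}, after the preparations of Sections~\ref{s:flat} and~\ref{s:cancel}.

The condition $n\ge2$ is necessary. Take $X=\C/2\pi\Z$, the real circle $c$, and the weight $w=|\cos z+\varepsilon||\dd z|$ discussed in \cite{LY1}, with $0<\varepsilon<1/\pi$. By Liouville's theorem the right-hand side of \eqref{dual} is $2\pi\varepsilon$. The closed form $\max(|\cos x|-\varepsilon,0)\,\dd x$ is dominated by $w$, so the left-hand side is at least $4-2\pi\varepsilon$.

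For $n\ge3$ one need not change the topology of the contour.

\begin{theorem}\label{thm:homotopy}
In the setting of Theorem~\ref{thm:dual}, let $n\ge3$. Let $M$ be a compact connected oriented smooth $n$-manifold, possibly with boundary, and let $F_0:M\to X$ be a smooth map that is surjective on fundamental groups. Then
\[
\inf_F W(F)=\max\Big\{\Big|\int_MF_0^*\eta\Big|:\ \eta\text{ holomorphic},\ |\eta|\le w\Big\},
\]
where $F$ ranges over the Lipschitz maps homotopic to $F_0$ relative to $\partial M$. If $\partial M=\varnothing$, smooth maps give the same infimum.
\end{theorem}

We prove Theorem~\ref{thm:homotopy} in Section~\ref{s:homotopy}. The reduction of homotopy to homology is the one White \cite{Wh} used for the area functional.

We now turn to the sign problem. Let $H$ be a compact connected Lie group of dimension $n\ge3$, for instance $U(1)^n$ or a power of $SU(3)$. Let $X$ be a connected open neighborhood of $H$ in its complexification $H_\C$ such that $\pi_1(H)\to\pi_1(X)$ is onto. Let $\Omega$ be a holomorphic $n$-form on $X$ with $Z=\int_H\Omega\ne0$. It may have zeros, as it does in the presence of a fermion determinant. Set
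\[
\langle h\rangle=\frac1Z\int_Hh\Omega,\qquad
\mathsf s(X)=\sup_F\frac{|Z|}{\int_H|F^*\Omega|},
\]
where $F:H\to X$ ranges over the smooth maps homotopic in $X$ to the inclusion. Thus $\mathsf s(X)$ is the best average phase available in $X$.

\begin{corollary}\label{cor:phase}
We have
\[
1/\mathsf s(X)=\max\big\{|\langle h\rangle|:\ h\text{ holomorphic on }X,\ |h|\le1\big\}.
\]
In particular, $\mathsf s(X)=1$ if $X=H_\C$.
\end{corollary}

In other words, the only obstruction to improving the average phase is a bounded holomorphic observable whose average exceeds its supremum. For $n=2$ the same formula holds if homologous cycles are used in place of homotopic maps.

The last assertion contradicts the no-go statement of \cite{LY2} quoted in the Introduction whenever $Z\ne0$. Obstructions in one variable do exist, as the example above shows, but they cannot be multiplied. A wedge product of dominated $1$-forms need not be dominated: $\dd z_1\wedge\dd\bar z_2$ does not vanish on the line $z_1=z_2$, while $\dd z_1\wedge\dd z_2$ does.

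For deformations of bounded size there is a true obstruction, and Corollary~\ref{cor:phase} locates it. Let $n\ge1$, let $f$ be holomorphic on $(\C/2\pi\Z)^n$, and let $\Omega=f\,\dd z$ have nonzero integral over the real torus. For $R>0$ put
\[
X_R=\{|\im z_j|<R,\ 1\le j\le n\},\qquad
\Lambda_f(R)=\sup\big\{|\langle h\rangle|:\ h\text{ holomorphic on }X_R,\ |h|\le1\big\}.
\]
Thus $\mathsf s(X_R)=1/\Lambda_f(R)$ when $n\ge3$. We define the \emph{critical width} and the moments by
\[
R_*(f)=\inf\{R>0:\ \Lambda_f(R)=1\},\qquad m_k=\langle e^{\ic k\cdot z}\rangle,\quad k\in\Z^n,
\]
and we write $|k|=\sum_j|k_j|$.

\begin{theorem}\label{thm:width}
For $R>0$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda_f(R)=1$;
\item[(ii)] there is a probability measure $\nu$ on $\overline X_R$ with $\int e^{\ic k\cdot z}\dd\nu=m_k$ for all $k\in\Z^n$;
\item[(iii)] $R\ge R_*(f)$.
\end{itemize}
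Moreover, if $\rho\ge0$ is the least number such that $|m_k|\le e^{\rho|k|}$ for all $k$, then
\begin{equation}\label{logn}
\rho\le R_*(f)\le\rho+\log(8n).
\end{equation}
\end{theorem}

Hence, for $n\ge3$, contours with average phase arbitrarily close to one need exactly the width that positive representations need. If $\rho$ stays bounded as the lattice grows, a width $\log n+\mathcal O(1)$ suffices. The lower bound in \eqref{logn} corresponds to Salcedo's bound \cite{Sal2}. For product weights we obtain the exact exponential rate.

\begin{theorem}\label{thm:product}
Let $f(z)=\varphi(z_1)\cdots\varphi(z_n)$ with $n\ge3$. Then
\begin{equation}\label{rate}
\mathsf s(X_R)=\Lambda_\varphi(R)^{-n}.
\end{equation}
The critical width $R_*(\varphi)$ is finite, and it is positive unless $\varphi/\int_0^{2\pi}\varphi\,\dd x\ge0$ on the real line. If $\varphi$ is even and has moments $m_k$, then $R\ge R_*(\varphi)$ if and only if
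\begin{equation}\label{pR}
p_R(x):=1+2\sum_{k\ge1}\Big(\frac{\re m_k}{\cosh kR}\cos kx-\frac{\im m_k}{\sinh kR}\sin kx\Big)\ge0,\qquad x\in\R.
\end{equation}
\end{theorem}

Two-dimensional $U(1)$ gauge theory with open boundary conditions, written in plaquette variables, is the case $\varphi(z)=e^{\beta\cos z}$, where $m_k=I_k(\beta)/I_0(\beta)$. For every non-real $\beta$ with $I_0(\beta)\ne0$ it therefore has a sharp transition at a width $0<R_*<\infty$ that is independent of the volume. The best average phase decays exponentially when $R<R_*$ and equals one when $R\ge R_*$. We prove Theorems~\ref{thm:width} and~\ref{thm:product} in Section~\ref{s:tubes}.

Finally, Theorem~\ref{thm:dual} evaluates the extremal volume of \cite{Pac}, which up to normalization is the left-hand side below.

\begin{corollary}\label{cor:extremal}
Let $X$ be compact, $n\ge2$, and let $c$ be an $n$-cycle. Then
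\[
\sup_\Omega\frac{\|c\|_{|\Omega|}^2}{\int_X|\Omega\wedge\overline\Omega|}
=\sup_\eta\frac{|\int_c\eta|^2}{\int_X|\eta\wedge\overline\eta|},
\]
where $\Omega$ ranges over the nonzero smooth $(n,0)$-forms and $\eta$ over the nonzero holomorphic ones. The right-hand side is read as zero if there are none.
\end{corollary}

Both corollaries are proven in Section~\ref{ss:cor}. All our statements concern infima. We do not claim that they are attained, that the contours are embedded or are graphs over the real domain, or that they can be found efficiently.

\section{Ribbons and Rings}\label{s:flat}

In this section we work in $\C^n$ with the flat cost. We write $c\sim c'$ if $[c-c']_{\C^n}=0$. This is an equivalence relation. It is compatible with sums and is preserved by invertible complex affine maps, which multiply all costs by a constant.

\subsection{Ribbons}

For smooth functions $\zeta,u,v:[0,1]\to\C$, the \emph{ribbon} $E(\zeta;u,v)$ is the cell
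\[
(t,s,y)\mapsto\big(\zeta(t),\,(1-s)u(t)+sv(t),\,y\big),\qquad (t,s,y)\in[0,1]\times[0,1]\times[0,1]^{n-2}.
\]
The integral of $\dd z$ over it is $\int(v-u)\dd\zeta$, and its cost is $\int|v-u||\dd\zeta|$. For a path made of several smooth arcs we add the ribbons over the arcs, and $u,v$ may jump at the junctions. Ribbons obey two rules.

First,
\begin{equation}\label{R1}
E(\zeta;u,v)+E(\zeta;v,v')\equiv E(\zeta;u,v').
\end{equation}
To see this, let the second coordinate range over the triangle with vertices $u(t),v(t),v'(t)$ and apply Convention~\ref{cells}. Three facets are the ribbons in \eqref{R1}, and on each of the others some coordinate is constant.

Second, let $u,v$ be holomorphic in a plane domain, and let $\zeta_\tau$, $0\le\tau\le1$, be a homotopy of closed paths in this domain, smooth on each arc. Then
\begin{equation}\label{R2}
E(\zeta_0;u,v)\equiv E(\zeta_1;u,v),
\end{equation}
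where $u,v$ are evaluated along the paths. Indeed, use $\tau$ as an additional parameter. The facets $s=0$ and $s=1$ lie in the complex hypersurfaces $z_2=u(z_1)$ and $z_2=v(z_1)$. The facets $y_j=0,1$ are null, and the facets at the ends of the arcs cancel in pairs.

\begin{lemma}\label{lem:jordan}
Let $\gamma$ be a piecewise smooth Jordan curve, and let $u,v$ be piecewise smooth functions on it with $\oint_\gamma(v-u)\dd\zeta=0$. Then $E(\gamma;u,v)\sim0$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ surrounds the origin. By Walsh's theorem \cite[Chapter~II]{Wal}, Laurent polynomials are then uniformly dense in $C(\gamma)$, and hence dense in $L^1(\gamma)$. Approximate $u,v$ in $L^1(\gamma)$ by Laurent polynomials $\tilde u,\tilde v$. After subtracting a small multiple of $1/\zeta$ from $\tilde v$, we may assume that $\tilde v-\tilde u$ has no residue. By \eqref{R1},
\[
E(\gamma;u,v)\equiv E(\gamma;u,\tilde u)+E(\gamma;\tilde u,\tilde v)+E(\gamma;\tilde v,v),
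\]
and the first and third terms have arbitrarily small cost.

Write $\tilde v-\tilde u=g_++g_-$, where $g_+$ is a polynomial and $g_-(\zeta)=\mathcal O(\zeta^{-2})$ at infinity. By \eqref{R1} and \eqref{R2}, for every $\lambda>0$,
\[
E(\gamma;\tilde u,\tilde v)\equiv E(\lambda\gamma;\tilde u,\tilde u+g_+)+E(\lambda^{-1}\gamma;\tilde u+g_+,\tilde v).
\]
The cost of the right-hand side is at most $\int_{\lambda\gamma}|g_+||\dd\zeta|+\int_{\lambda^{-1}\gamma}|g_-||\dd\zeta|$, which tends to zero with $\lambda$.
\end{proof}

\subsection{Scissors Congruence}

For $p\in\C^n$ and a complex $n\times n$ matrix $A$, let $P(p,A)$ be the \emph{parallelepiped} $x\mapsto p+Ax$, $x\in[0,1]^n$. For $q\in\C$ define the \emph{rings}
\[
\mathsf R_1(q)=E\Big(e^{2\pi\ic t};\,0,\,\frac q{2\pi\ic\zeta}\Big),\qquad \mathsf R_j(q)=L_j\mathsf R_1(q),
\]
where $L_j$ is a fixed signed permutation matrix with $\det L_j=1$ and $L_je_1=e_j$, and $L_1=I$. The integral of $\dd z$ over $\mathsf R_j(q)$ is $q$, and its cost is $|q|$.

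\begin{proposition}\label{prop:scissors}
If $c$ is an integer combination of parallelepipeds and rings, then $[c]_{\C^n}=|\int_c\dd z|$.
\end{proposition}

\begin{proof}
Put $S(q)=E([0,1];0,q)=P(0,\operatorname{diag}(1,q,1,\dots,1))$.

Consider two ribbons over disjoint smooth Jordan arcs with the same integral of $\dd z$. There is a piecewise smooth Jordan curve that runs through the first arc forward and through the second backward. Set $u=v=0$ on the rest of this curve. Lemma~\ref{lem:jordan} shows that the two ribbons are equivalent. Comparing with a ribbon over a distant segment, we obtain
\begin{equation}\label{arc}
E(\zeta;u,v)\sim S\Big(\int(v-u)\dd\zeta\Big)
\end{equation}
for every smooth Jordan arc $\zeta$. Together with \eqref{R1} this gives
\begin{equation}\label{add}
S(q)+S(q')\sim E([0,1];0,q)+E([0,1];q,q+q')\equiv S(q+q').
\end{equation}

Let $E_{jk}$ be the matrix units and let $a\in\C$. The cells $P(ae_1,I)$ and $P(0,I+aE_{21})$ are ribbons over segments, with integral $1$. By \eqref{arc} both are equivalent to $P(0,I)$. Permuting the coordinates and the parameters simultaneously, we get the same for $P(ae_j,I)$ and $P(0,I+aE_{jk})$, $j\ne k$. For invertible $A$, the map $z\mapsto p+Az$ turns these relations into
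\[
P(p+aAe_j,A)\sim P(p,A)\sim P\big(p,A(I+aE_{jk})\big).
\]
The columns of $A$ span $\C^n$, and the matrices $I+aE_{jk}$ generate $SL(n,\C)$. Hence $P(p,A)\sim S(\det A)$. This also holds for singular $A$, because then both cells are null.

Cutting the circle into two halves and using \eqref{arc} and \eqref{add}, we get $\mathsf R_1(q)\sim S(q)$. Therefore $\mathsf R_j(q)\sim L_jS(q)\sim S(q)$. Now \eqref{add} gives $c\sim S(\int_c\dd z)$, and so $[c]_{\C^n}\le|\int_c\dd z|$. The opposite inequality follows from Stokes' theorem.
\end{proof}

The chains that realize this congruence may be very large, but each of them is bounded. Denote by $p+\delta c$ the image of $c$ under $z\mapsto p+\delta z$. By scaling, if $c$ is as in Proposition~\ref{prop:scissors} and $|\int_c\dd z|<\varepsilon$, there is $\delta_0=\delta_0(c,\varepsilon)>0$ such that
\begin{equation}\label{scaled}
[p+\delta c]_{3\Delta}\le\varepsilon\delta^n,\qquad p\in\Delta,\quad 0<\delta<\delta_0.
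\end{equation}

\subsection{Transport of Rings}

The next lemma moves a small ring over a distance much larger than its size.

\begin{lemma}\label{lem:transport}
Fix $q\in\C$ and $0<r\le1/2$. Uniformly for $p,p'\in\Delta$ with $\max_j|p_j-p_j'|\le r$,
\[
\big[(p+\delta\mathsf R_1(q))-(p'+\delta\mathsf R_n(q))\big]_{3\Delta}\le\big(2nr|q|+o(1)\big)\delta^n\quad\text{as }\delta\to0.
\]
\end{lemma}

\begin{proof}
Let $\delta\le1/2$, $\delta|q|\le1$, $|\ell|\le r$, and $\lambda=\ell/\delta$. Put $u_\lambda(\zeta)=q/(2\pi\ic(\zeta-\lambda))$. The cell $\lambda e_1+\mathsf R_1(q)$ is the ribbon between $0$ and $u_\lambda$ over the unit circle centered at $\lambda$. Deform this circle to the circle $T=\{|\zeta|=1/\delta\}$ by
\[
\zeta_\tau(t)=(1-\tau)(\lambda+e^{2\pi\ic t})+\tau\delta^{-1}e^{2\pi\ic t}.
\]
Along this homotopy $|\zeta_\tau-\lambda|\ge1$ and $|\zeta_\tau|\le1/\delta$. Do the same with $0$ in place of $\lambda$. By \eqref{R2} and \eqref{R1},
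\[
\mathsf R_1(q)-\big(\lambda e_1+\mathsf R_1(q)\big)\equiv E(T;u_\lambda,u_0),
\]
and the cost of the last ribbon is
\[
\frac{|q|}{2\pi}\int_T\frac{|\lambda|\,|\dd\zeta|}{|\zeta||\zeta-\lambda|}\le\frac{|q||\ell|}{1-|\ell|}\le2r|q|.
\]
All the chains used lie in $\delta^{-1}\overline\Delta$. Applying $z\mapsto p+\delta L_jz$, we see that $p+\delta\mathsf R_j(q)$ can be moved by $\ell e_j$ inside $3\Delta$ at a cost of at most $2r|q|\delta^n$.

Now go from $p$ to $p'$ one coordinate at a time. The intermediate points lie in $\Delta$. Between two steps replace $\mathsf R_j(q)$ by $\mathsf R_{j+1}(q)$, which costs $o(\delta^n)$ by \eqref{scaled}.
\end{proof}

\section{Cancellation}\label{s:cancel}

In this section we show that parts of a chain which are close in $X$ can be made to cancel, whatever their tangent planes are.

\begin{proposition}\label{prop:cancel}
Let $c_k\equiv c$ be chains in a fixed compact set $K\subset X$, with $W_0(c_k)\le N$ for all $k$. Let $\alpha$ be a smooth compactly supported $(0,n)$-form such that
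\[
\int_{c_k}\eta\to\int_X\eta\wedge\alpha
\]
for every continuous $(n,0)$-form $\eta$. Then $\|c\|\le\int_Xw|\alpha|$.
\end{proposition}

Cover $K$ by the parts $\frac12\Delta$ of finitely many standard charts. Below, $C$ denotes constants that depend only on these charts and on $n,w,w_0$. For a chain $\gamma$, let $\mathfrak m_\gamma$ be the positive measure on $X$ obtained by pushing forward the densities that define $W_0(\gamma)$. Its mass is $W_0(\gamma)$. Passing to a subsequence, we assume that $\mathfrak m_{c_k}$ converges weak$^*$ to a measure $\mathfrak m$.

Fix $0<r\le1/2$. Cover $K$ by finitely many coordinate balls $B_l$, each of diameter at most $r$ and contained in the part $\Delta$ of one of our charts. Choose the radii so that $\mathfrak m$ and all the $\mathfrak m_{c_k}$ vanish on every $\partial B_l$. Put $Y_l=B_l\setminus\bigcup_{j<l}B_j$, discard the empty sets, and pick $p_l\in Y_l$. All quantities with index $l$ are computed in the chart of $B_l$. Set
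\[
Q_l(\gamma)=\int_\gamma\mathbf 1_{Y_l}\,\dd z.
\]

\subsection{An Estimate for One Chain}

\begin{lemma}\label{lem:one}
If $\gamma$ is one of the chains $c_k$, then
\[
\|\gamma\|\le\sum_lw_z(p_l)\,|Q_l(\gamma)|+Cr\,W_0(\gamma).
\]
\end{lemma}

\begin{proof}
Fix $0<\varepsilon<1$. In this proof the constants in $\mathcal O(\cdot)$ may depend on $\gamma$ and on the sets $Y_l$, but not on $\varepsilon$ or $\delta$. The symbol $o(1)$ refers to $\delta\to0$ with $\varepsilon$ fixed.

\emph{Step 1: parallelepipeds.} Write $\gamma$ as a sum of terms $s\sigma$ with $s=\pm1$, repeating each simplex according to its multiplicity. Subdivide the parameter simplices by the cubical grid of mesh $\delta$. The incomplete cubes have total cost $\mathcal O(\delta)$, and there are $\mathcal O(\delta^{-n})$ complete ones. Assign a complete cube $x_0+\delta[0,1]^n$ to the index $l$ for which $p=\sigma(x_0)\in Y_l$.

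In the corresponding chart, $D\sigma(x_0)$ is a complex $n\times n$ matrix from a bounded set. Choose $A$ within distance $\varepsilon$ of it, from a finite set of matrices that does not depend on $\delta$. On $[0,1]^n$ the maps $\sigma(x_0+\delta x)$ and $p+\delta Ax$ have derivatives $\mathcal O(\delta)$ and differ by $\mathcal O((\varepsilon+\delta)\delta)$. The side facets of the linear homotopy between them thus have cost $\mathcal O((\varepsilon+\delta)\delta^n)$. By Convention~\ref{cells},
\begin{equation}\label{step1}
\Big\|\gamma-\sum s\big(p+\delta P(0,A)\big)\Big\|\le\mathcal O(\varepsilon)+o(1),
\end{equation}
where the sum is over all complete cubes.

The function $\mathbf 1_{Y_l}(\sigma)\det D\sigma$ can be discontinuous only where $\sigma\in\partial Y_l$ and $\det D\sigma\ne0$. This set has measure zero because $\mathfrak m_\gamma(\partial Y_l)=0$. The Riemann sums of this function therefore converge, and
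\begin{equation}\label{riemann}
\begin{aligned}
\delta^n\sum_{\text{cubes of }l}s\det A&=Q_l(\gamma)+\mathcal O(\varepsilon)+o(1),\\
\delta^n\sum_{\text{all cubes}}|\det A|&\le CW_0(\gamma)+\mathcal O(\varepsilon)+o(1).
\end{aligned}
\end{equation}

\emph{Step 2: rings.} Choose $\kappa_l$ with $|\kappa_l|=\varepsilon$ and $Q_l(\gamma)/\kappa_l\ge0$. For each cube of index $l$ choose integers $a,b$, depending only on $s,A,l$, such that
\[
|s\det A-\kappa_l(a+\ic b)|<\varepsilon.
\]
Then $\varepsilon(|a|+|b|)\le\sqrt2(|\det A|+\varepsilon)$. Only finitely many chains
\[
sP(0,A)-a\mathsf R_1(\kappa_l)-b\mathsf R_1(\ic\kappa_l)
\]
occur, and over each of them the integral of $\dd z$ has modulus less than $\varepsilon$. By \eqref{scaled}, for small $\delta$ we may replace every term of the sum in \eqref{step1} by
\[
a\big(p+\delta\mathsf R_1(\kappa_l)\big)+b\big(p+\delta\mathsf R_1(\ic\kappa_l)\big),
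\]
with a total error $\mathcal O(\varepsilon)$ in $\|\cdot\|$.

\emph{Step 3: transport.} Move these rings to $p_l$ by Lemma~\ref{lem:transport}. By the second line of \eqref{riemann}, the total error is at most
\[
C\sum(|a|+|b|)\big(2nr\varepsilon+o(1)\big)\delta^n\le Cr\,W_0(\gamma)+\mathcal O(\varepsilon)+o(1).
\]
All the rings of index $l$ are now copies of two fixed cells, so their coefficients add. The resulting chain is
\[
\sum_l\Big(a_l\big(p_l+\delta\mathsf R_n(\kappa_l)\big)+b_l\big(p_l+\delta\mathsf R_n(\ic\kappa_l)\big)\Big),
\]
where $a_l,b_l$ are the sums of $a,b$ over the cubes of index $l$. Its cost is at most
\[
\sum_l\big(w_z(p_l)+o(1)\big)\,\varepsilon\delta^n(|a_l|+|b_l|).
\]
The first line of \eqref{riemann} and the choice of $\kappa_l$ give
\[
\varepsilon\delta^n(a_l+\ic b_l)=|Q_l(\gamma)|+\mathcal O(\varepsilon)+o(1).
\]
Hence $\varepsilon\delta^n(|a_l|+|b_l|)\le|Q_l(\gamma)|+\mathcal O(\varepsilon)+o(1)$. Add the errors of the three steps, let $\delta\to0$, and then let $\varepsilon\to0$.
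\end{proof}

\subsection{Proof of Proposition~\ref{prop:cancel}}

Near $\overline B_l$, the complex measures $g\mapsto\int_{c_k}g\,\dd z$ are dominated by $C\mathfrak m_{c_k}$ and converge weak$^*$ to $\alpha_z\dd V$. Since $\mathfrak m(\partial Y_l)=0$, it follows that $Q_l(c_k)\to\int_{Y_l}\alpha_z\dd V$. As $\|c_k\|=\|c\|$, Lemma~\ref{lem:one} gives
\[
\|c\|\le\sum_lw_z(p_l)\int_{Y_l}|\alpha_z|\,\dd V+CrN.
\]
The functions $w_z$ are uniformly continuous on $\overline\Delta$ in each of the finitely many charts. So the right-hand side is at most $\int_Xw|\alpha|+o(1)$ as $r\to0$. \qed

\section{Duality}\label{s:dual}

In this section we find enough forms $\alpha$ to which Proposition~\ref{prop:cancel} applies, and prove Theorem~\ref{thm:dual} and its corollaries.

\subsection{Attainable Functionals}

We call a functional $T$ on continuous $(n,0)$-forms \emph{attainable} if there are a compact set $K$, a number $N$, and chains $\gamma_k\equiv0$ in $K$ such that
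\[
\limsup_k W_0(\gamma_k)\le N\qquad\text{and}\qquad\int_{\gamma_k}\eta\to T(\eta)\quad\text{for all }\eta.
\]
Attainable functionals vanish on holomorphic forms, and their finite sums are attainable. A weak$^*$ limit of a sequence of functionals that are attainable with the same $K$ and $N$ is attainable. This follows by a diagonal argument, since the space of continuous forms on $K$ is separable.

\begin{lemma}\label{lem:attain}
In a standard chart, let $\phi$ be a distribution with compact support in $\Delta$ such that $\nu=\partial\phi/\partial\bar z_j$ is a complex measure. Then $g\,\dd z\mapsto\int g\,\dd\nu$ is attainable.
\end{lemma}

\begin{proof}
We may take $j=1$. Mollifying $\phi$ does not increase the total variation of $\nu$. It is thus enough to treat smooth $\phi$, provided that we obtain $K=2\overline\Delta$ and $N=C\int|\partial\phi/\partial\bar z_1|\dd V$ with $C$ independent of $\phi$.

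For $z'\in\delta(\Z+\ic\Z)^{n-1}$ in the unit polydisc of $\C^{n-1}$, put $u(\zeta)=\frac\ic2\delta^n\phi(\zeta,z')$ and consider the map
\[
(\xi_1,\xi_2,s,y)\mapsto\big(\zeta,\ z'+(s\,u(\zeta),\delta y)\big),\qquad\zeta=\xi_1+\ic\xi_2,
\]
on $[-1,1]^2\times[0,1]\times[0,1]^{n-2}$. Since $u$ vanishes on the boundary of the square, some coordinate is constant on every facet except $s=1$. The facet $s=1$ is therefore $\equiv0$. On it, the pull-back of $\dd z$ is
\[
\delta^{n-2}\,\dd\zeta\wedge\dd u\wedge\dd y=\delta^{2n-2}\,\frac{\partial\phi}{\partial\bar z_1}(\zeta,z')\,\dd\xi_1\wedge\dd\xi_2\wedge\dd y.
\]
Let $\gamma_\delta$ be the sum of these cells over $z'$. Then $\int_{\gamma_\delta}g\,\dd z$ and the flat cost of $\gamma_\delta$ are, up to $o(1)$, Riemann sums in $z'$. As $\delta\to0$ they tend to $\int g\,\dd\nu$ and $\int|\partial\phi/\partial\bar z_1|\dd V$, respectively.
\end{proof}

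Denote by $\mathcal D^{0,q}$ the space of smooth compactly supported $(0,q)$-forms on $X$.

\begin{lemma}\label{lem:alpha}
For every chain $c$ there is $\alpha_0\in\mathcal D^{0,n}$ such that, for all $\alpha\in\alpha_0+\bar\partial\mathcal D^{0,n-1}$, the functional $\eta\mapsto\int_X\eta\wedge\alpha-\int_c\eta$ is attainable.
\end{lemma}

\begin{proof}
By a partition of unity, $\eta\mapsto\int_c\eta$ is a finite sum of functionals $g\,\dd z\mapsto\int g\,\dd\mu$, where each $\mu$ is a complex measure in the part $\frac12\Delta$ of a standard chart.

Let $\chi$ be a smooth radial probability density on $\C$ supported in $|\zeta|<1/4$, and put $\psi=(\pi\zeta)^{-1}-(\pi\zeta)^{-1}*\chi$. This function is integrable, it vanishes for $|\zeta|\ge1/4$ by the mean value property, and $\partial\psi/\partial\bar\zeta$ is the unit mass at $0$ minus $\chi$. Let $*_j$ denote convolution in the variable $z_j$, and set $\mu_0=\mu$, $\mu_j=\chi*_j\mu_{j-1}$. Then $\mu_n$ has a smooth density, and
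\[
\mu_j-\mu_{j-1}=-\frac{\partial}{\partial\bar z_j}(\psi*_j\mu_{j-1}).
\]
All supports lie in $\frac34\overline\Delta$. By Lemma~\ref{lem:attain}, $\mu_n-\mu$ defines an attainable functional. Summing the smooth measures $\mu_n$ over the charts gives $\alpha_0$.

If $\beta\in\mathcal D^{0,n-1}$, split $\beta$ by a partition of unity. Then $\eta\mapsto\int\eta\wedge\bar\partial\beta$ becomes a finite sum of functionals of the kind treated in Lemma~\ref{lem:attain}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dual}}

If $\eta$ is holomorphic and $|\eta|\le w$, then $|\int_c\eta|=|\int_{c+\partial b}\eta|\le W(c+\partial b)$ for every $b$. Hence $|\int_c\eta|\le\|c\|$.

For the converse, take $\alpha$ as in Lemma~\ref{lem:alpha}, and let $\gamma_k\equiv0$ be chains that attain the corresponding functional. Proposition~\ref{prop:cancel} applies to $c_k=c+\gamma_k$. Therefore
\[
\|c\|\le d:=\inf_{\beta\in\mathcal D^{0,n-1}}\int_Xw\,|\alpha_0+\bar\partial\beta|.
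\]
By the Hahn--Banach theorem there is a linear functional $\mathcal L$ on $\mathcal D^{0,n}$ with
\[
|\mathcal L(\alpha)|\le\int_Xw|\alpha|,\qquad \mathcal L(\bar\partial\mathcal D^{0,n-1})=0,\qquad \mathcal L(\alpha_0)=d.
\]
The first property means that $\mathcal L(\alpha)=\int\eta\wedge\alpha$ for a measurable $(n,0)$-form $\eta$ with $|\eta|\le w$ almost everywhere. The second means that $\bar\partial\eta=0$ in the sense of distributions. Thus $\eta$ is holomorphic, and $|\eta|\le w$ everywhere by continuity. Since attainable functionals vanish on $\eta$,
\[
\int_c\eta=\int_X\eta\wedge\alpha_0=d\ge\|c\|.
\]
This proves \eqref{dual}, and shows that the maximum is attained. \qed

\subsection{Proofs of Corollaries~\ref{cor:phase} and~\ref{cor:extremal}}\label{ss:cor}

Apply Theorem~\ref{thm:homotopy}, proven in the next section, with $w=|\Omega|$. If $\eta$ is holomorphic and $|\eta|\le|\Omega|$, then $h=\eta/\Omega$ is bounded by one off the zeros of $\Omega$, and so extends holomorphically to $X$. This gives the formula of Corollary~\ref{cor:phase}. A bounded holomorphic function on $H_\C$ is constant on the cosets of every complex one-parameter subgroup, and is therefore constant.

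In Corollary~\ref{cor:extremal}, the inequality $\ge$ follows from $\|c\|_{|\eta|}\ge|\int_c\eta|$. For the converse, Theorem~\ref{thm:dual} gives a holomorphic $\eta$ with $\|c\|_{|\Omega|}=|\int_c\eta|$ and $|\eta\wedge\overline\eta|\le|\Omega\wedge\overline\Omega|$. \qed

\section{Homotopy Classes}\label{s:homotopy}

In this section we prove Theorem~\ref{thm:homotopy}. The argument is Hopf's cancellation of preimages with opposite signs, compare \cite{Wh}. We give it in full because our integrand is not elliptic.

The lower bound for $W(F)$ follows from Stokes' theorem. For the upper bound, triangulate $M$ smoothly, order the vertices, and let $c$ be the image of the fundamental chain under $F_0$. Let
\[
\gamma=c+\partial b=\sum_ed_e\sigma_e
\]
with distinct $\sigma_e$. By Theorem~\ref{thm:dual}, it suffices to find an admissible map $F$ with $W(F)=W(\gamma)$.

\subsection{A Polyhedral Model}

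Form the finite complex $Y$ whose cells are the singular simplices obtained from the triangulation of $M$, those occurring in $b$, and all their faces. It comes with Lipschitz maps $\iota:M\to Y$ and $G:Y\to X$ such that $G\circ\iota=F_0$.

Add edges to make $Y$ connected, and extend $G$ over them. For each of finitely many generators of $\pi_1(Y)$, choose a loop in $M$ with the same image in $\pi_1(X)$. Attach a $2$-cell that identifies the two loops, and extend $G$ over it as a Lipschitz map. Now $\iota$ is surjective on fundamental groups. Let $Y'$ and $Y''$ be the skeleta of dimensions $n$ and $n-1$. Since $n\ge3$, the added cells lie in $Y''$.

The class of $\iota$ in $H_n(Y',Y'')$ is $c$. For each simplex of $b$, counted with its sign and multiplicity, modify $\iota$ on a small interior ball by adding the boundary sphere of this simplex, joined to $\iota(M)$ by a path in $Y'$. We obtain a map $\Phi:M\to Y'$ of class $\gamma$ that is homotopic to $\iota$ in $Y$ relative to $\partial M$.

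\subsection{Removal of Opposite Sheets}

By transversality, after a homotopy we may assume the following. Each open $n$-cell $e$ contains a closed round ball $D_e$ such that $\Phi^{-1}(\operatorname{int}D_e)$ is the union of the interiors of finitely many disjoint smooth balls, each mapped diffeomorphically onto $D_e$. The signs of these diffeomorphisms add up to $d_e$. Put $Y^\circ=Y'\setminus\bigcup_e\operatorname{int}D_e$.

Suppose that two balls $B,B'$ over the same $D_e$ have opposite signs. Choose $x\in\partial B$ and $x'\in\partial B'$ with $\Phi(x)=\Phi(x')$. As $n\ge3$, removing the balls changes neither $\pi_1(M)$ nor $\pi_1(Y')$. Since $\Phi$ is surjective on fundamental groups, we can join $x$ to $x'$ outside the balls by an arc whose image is a contractible loop in $Y^\circ$. By general position we may take this arc embedded in the interior of $M$.

A thin regular neighborhood $B''$ of the union of $B$, $B'$, and the arc is an $n$-ball. The class of $\Phi|_{B''}$ in $\pi_n(Y',Y^\circ)$ is, up to sign, the class of $D_e$ minus its translate by that loop. It is therefore zero. Hence $\Phi|_{B''}$ is homotopic relative to $\partial B''$ to a map into $Y^\circ$, which removes $B$ and $B'$. After finitely many steps, exactly $|d_e|$ balls remain over each $D_e$.

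\subsection{The Final Map}

Let $D_e'$ be the ball concentric with $D_e$ of half the radius. Approximate $\Phi$ by a homotopic Lipschitz map that is unchanged on the remaining balls and on $\partial M$, and that avoids every $D_e'$ elsewhere. Let $\Psi:Y'\to Y'$ be the Lipschitz map that expands the interior of each $D_e'$ radially onto the open cell $e$ and sends the rest to $Y''$. It is homotopic to the identity relative to $Y''$.

The map $F=G\circ\Psi\circ\Phi$ is homotopic to $F_0$ relative to $\partial M$. It runs exactly $|d_e|$ times through each $\sigma_e$. The rest of $M$ is mapped into $G(Y'')$, which has $n$-dimensional measure zero, so there $DF$ has rank less than $n$ almost everywhere. Thus $W(F)=\sum|d_e|W(\sigma_e)=W(\gamma)$.

If $\partial M=\varnothing$, mollification gives smooth maps that converge to $F$ uniformly and whose derivatives converge boundedly almost everywhere. They are eventually homotopic to $F$, and their costs tend to $W(F)$. \qed

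\section{Tubes}\label{s:tubes}

\subsection{Proof of Theorem~\ref{thm:width}}

Assume (i). On trigonometric polynomials, the functional $h\mapsto\langle h\rangle$ has norm one in $C(\overline X_R)$. By the Hahn--Banach and Riesz theorems it is given by a complex measure $\nu$ of total variation one. Since $\int\dd\nu=1$, this measure is positive, which gives (ii).

Assume (ii), and let $h$ be holomorphic with $|h|\le1$ on $X_R$. The Fej\'er means of $h$ in the real directions are trigonometric polynomials bounded by one on $\overline X_R$. Their averages therefore have modulus at most one. They converge to $h$ uniformly on the real torus, and (i) follows.

Property (ii) persists when $R$ increases. By weak$^*$ compactness it also passes to the limit of a decreasing sequence of widths. Hence it is equivalent to (iii).

The function $e^{\ic k\cdot z-R|k|}$ is bounded by one on $X_R$. So (i) implies $|m_k|\le e^{R|k|}$ for all $k$, which is the lower bound in \eqref{logn}.

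For the upper bound we follow the classical derivation of Bohr's inequality from Carath\'eodory's. Let $h=\sum h_ke^{\ic k\cdot z}$ satisfy $|h|\le1$ on $X_R$. After a rotation, $h_0\ge0$. The function $x\mapsto1-\re h(x+\ic y)$ is non-negative and has mean $1-h_0$. Its Fourier coefficients are bounded by its mean, that is,
\[
\big|h_ke^{-k\cdot y}+\overline{h_{-k}}\,e^{k\cdot y}\big|\le2(1-h_0),\qquad k\ne0.
\]
Let $k\cdot y\to\pm R|k|$ and eliminate $h_{-k}$ from the two inequalities. This gives $|h_k|\le(1-h_0)/\sinh(R|k|)$, and therefore
\[
|\langle h\rangle|\le h_0+(1-h_0)\sum_{k\ne0}\frac{|m_k|}{\sinh(R|k|)}.
\]
For $R=\rho+\log(8n)$ we have $e^{-2R}\le1/64$, so the last sum is at most
\[
\frac{128}{63}\sum_{k\ne0}(8n)^{-|k|}=\frac{128}{63}\Big(\Big(1+\frac2{8n-1}\Big)^n-1\Big)\le\frac{128}{63}\big(e^{2/7}-1\big)<1.
\]
Thus $\Lambda_f(R)=1$. \qed

\subsection{Proof of Theorem~\ref{thm:product}}

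Testing with products $h(z_1)\cdots h(z_n)$ gives $\Lambda_f\ge\Lambda_\varphi^n$. Conversely, average a bounded holomorphic function on $X_R$ in one variable against $\varphi/\int\varphi$. The result is holomorphic in the other variables, and the supremum grows by a factor of at most $\Lambda_\varphi(R)$. After $n$ steps we get $\Lambda_f\le\Lambda_\varphi^n$. Now \eqref{rate} follows from Corollary~\ref{cor:phase}.

The moments of $\varphi$ are bounded, so $R_*(\varphi)<\infty$ by \eqref{logn}. Suppose that $R_*(\varphi)=0$. A weak$^*$ limit of the measures in Theorem~\ref{thm:width}(ii) is then a probability measure on the real circle with the same Fourier coefficients as $\varphi\,\dd x/\int\varphi\,\dd x$. Hence the latter measure is non-negative.

Let $\varphi$ be even, so that $m_{-k}=m_k$. We use representations on two parallel circles, as in \cite{Sal2}. If a measure as in Theorem~\ref{thm:width}(ii) exists, sweep it to the circles $\im z=\pm R$ by harmonic measure and symmetrize it under $z\mapsto-z$. Neither operation changes the moments.

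A real symmetric measure on these two circles is determined by its part $\nu_+$ on $\im z=R$. Put $a_k=\int e^{\ic kx}\dd\nu_+$. The measure has the required moments exactly when
\[
a_0=\tfrac12,\qquad e^{-kR}a_k+e^{kR}\,\overline{a_k}=m_k,\quad k\ge1.
\]
The only solution is
\[
a_k=\frac{\re m_k}{2\cosh kR}-\ic\,\frac{\im m_k}{2\sinh kR},\qquad k\ge1,
\]
that is, $\dd\nu_+=p_R(x)\,\dd x/(4\pi)$. Consequently, Theorem~\ref{thm:width}(ii) holds if and only if \eqref{pR} does. \qed

\end{document}
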